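# Relaxation Time of the XY Model in Large Volumes at Low Temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Langevin and heat-bath dynamics of the classical XY model on a cube of side $L$ in dimension $d\ge3$, at a fixed low temperature. The upper bound previously available for the relaxation time was $\exp(CL^{d-1})$, which is the correct order for the Ising model. We prove the bound $\exp(L^{d-2+o(1)})$ under periodic, free and arbitrary fixed boundary conditions, and show that the exponent $d-2$ is attained on the torus. The main step is an equilibrium estimate: whatever spins are prescribed on two distant sets, their interaction is at most of the order of a capacity, up to logarithms. The proof constructs separating layers on which all spins lie in a quarter circle, and rests on a multiscale count of the defects that obstruct such layers.

## 1. Introduction

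A spin system at low temperature equilibrates only after crossing the highest free energy barrier in its configuration space. For discrete spins this barrier is an interface, and its height is proportional to its area. A continuous symmetry allows an interface to spread over the whole sample, so one expects much lower barriers. To bound the relaxation time, however, one must exclude high barriers everywhere, including around configurations that are never seen in equilibrium. We refer to [Ma] for background.

#### XY model

We consider unit spins in the plane with ferromagnetic nearest-neighbor interaction and no external field, on a cube of side $L$ in $\mathbb Z^d$. This is the case $N=2$ of the $O(N)$ model. For $d\ge3$ it has long-range order at low temperatures [FSS]. We fix such a temperature and let $L$ grow.

#### Relaxation of models with continuous symmetry

The relaxation time of the $O(N)$ model is bounded at high temperatures [BB], and for $N\geq2$ it is at most linear in the volume on the complete graph [BM]. In one dimension, Cosco and Shapira [CS] showed that the winding number of the periodic XY chain becomes metastable when the inverse temperature $\beta$ grows like $\log L$. Caputo, Ott and Shapira [COS] then studied the dependence on $\beta$ for all $O(N)$ chains.

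The growth rate in the ordered phase on $\mathbb Z^d$ has remained open. In [COS] it is conjectured to be $O(L^d)$ at every fixed temperature and under every boundary condition, and even a polynomial bound is described as a notoriously difficult problem. The same paper anticipates topological bottlenecks on tori as $\beta\to\infty$.

To our knowledge, the best upper bound at a fixed low temperature has been $\exp(CL^{d-1})$. This bound comes from paying for every edge of a cross-section (cf. [Ma]). It makes no use of the symmetry, and it is of the right order for the Ising model [Th]. Fröhlich and Pfister [FP] proved that the surface tension of the XY model vanishes, which removes one particular barrier of surface order but does not bound the others.

#### Main results

We determine the worst-case growth rate for $d\ge3$ at low temperatures. Under every boundary condition,
$$\log T_{\rm rel}\le L^{d-2+o(1)}.$$
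A short separate argument shows that the exponent cannot be lowered on the torus. The upper bound is derived from an estimate on the influence of arbitrary boundary conditions, Theorem 3.1.

#### Challenges in the proof

Our argument has parallels with the analysis by Kim and Seo [KS] of the zero-field Ising and Potts models in large volumes. Two of its ideas have analogues here. The first is to distribute the energy among parallel strips, so that some strips must be monochromatic; they call these *bridges*. The second is to control entropy by cutting the set of defects into connected pieces that can be counted.

For continuous spins at a fixed temperature, no strip is monochromatic and defects have positive density. We therefore take a bridge to be a separating layer, of any shape, on which all spins lie in a fixed quarter circle. A classical correlation inequality shows that two such bridges interact no more strongly than two constant boundary conditions at a right angle. The latter interaction is bounded by the cost of a smooth twist.

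The difficulty is to produce bridges under an arbitrary boundary condition, which may force vortices into the system and which destroys reflection positivity. We proceed by induction on the scale. The estimate at scale $r/10$ compares the conditioned measure with the periodic one, under which long chains of defects can be counted. Some layer then carries only a small fraction of these chains, and a rotation of low energy turns it into a bridge. This gives the estimate at scale $r$.

#### Remarks on the cases left open

We do not treat $d=2$, $N\ge3$, or temperatures close to the critical one. Under free boundary conditions the relaxation time may well be polynomial, and we prove only the bound above.

## 2. Model

### 2.1. Spin systems

A configuration on a finite graph assigns an angle $\theta_x\in\mathbb R/2\pi\mathbb Z$ to each vertex. We write $S_x=e^{i\theta_x}$ and $\|\nabla f\|^2=\sum_{x\sim y}|f(x)-f(y)|^2$, the sum being over edges. The Hamiltonian is
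$$H(\theta)=\sum_{x\sim y}\big(1-\cos(\theta_x-\theta_y)\big)=\tfrac12\|\nabla S\|^2,$$
and the Gibbs measure is proportional to $e^{-\beta H(\theta)}d\theta$.

On $\Lambda=\{1,\dots,L\}^d$ we denote the Gibbs measure by $\mu^{\mathsf b}$. The boundary condition $\mathsf b$ is periodic, free, or given by an arbitrary fixed configuration outside $\Lambda$.

We also use an auxiliary torus $\mathbb T=(\mathbb Z/M\mathbb Z)^d$ with $M$ even, whose Gibbs measure is denoted by $\mu$. Distances are in the supremum norm, and paths are nearest-neighbor paths. For $A\subseteq\mathbb T$, let $p(\theta_A)$ be the density of the spins in $A$ with respect to the uniform probability measure. It is continuous and positive. For disjoint $A,B$, set
$$\Psi(A,B)=\sup_{\theta}\Big|\log\frac{p(\theta_A,\theta_B)}{p(\theta_A)\,p(\theta_B)}\Big|.$$

Throughout, $d\ge3$ and $\beta$ are fixed, and $L,M$ are large. Constants $C,c$ may depend on $d$ and $\beta$, while $C_d,c_d$ depend only on $d$.

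### 2.2. Dynamics

Let $\mathrm{Var}_x$ be the conditional variance given all spins except $\theta_x$. The heat-bath and Langevin dynamics have Dirichlet forms
$$\mathcal D(f)=\sum_x\mu^{\mathsf b}(\mathrm{Var}_xf)\qquad\text{and}\qquad\mathcal E(f)=\frac1\beta\sum_x\mu^{\mathsf b}(|\partial_xf|^2).$$
Their relaxation times $T^{\mathsf b}_{\rm HB}$ and $T^{\mathsf b}_{\rm Lan}$ are the suprema of $\mathrm{Var}(f)/\mathcal D(f)$ and $\mathrm{Var}(f)/\mathcal E(f)$. Single-site conditional densities are bounded above and below, so the Poincaré inequality on the circle gives $\mathcal D\le C\mathcal E$. Hence
$$T^{\mathsf b}_{\rm Lan}\le C\,T^{\mathsf b}_{\rm HB}.\tag{2.1}$$

## 3. Main Result

There is a constant $\beta_0=\beta_0(d)$ such that the statements of this section hold for all $\beta\ge\beta_0$.

### 3.1. Influence of boundary conditions

**Theorem 3.1.** *Let $M$ be a large power of two and let $r\ge2$. If $A,B\subseteq\mathbb T$ are non-empty and $\operatorname{dist}(A,B)\ge r$, then*
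$$\Psi(A,B)\le C(\log M)^{34}\,\frac{|\mathbb T\setminus(A\cup B)|}{r^2}.$$

For example, take any two boundary conditions on a cube of side $3r$. The resulting laws on the central cube of side $r$ have a density ratio of at most $\exp(Cr^{d-2}(\log r)^{34})$.

### 3.2. Relaxation time

**Theorem 3.2.** *For all large $L$ and every boundary condition $\mathsf b$,*
$$T^{\mathsf b}_{\rm HB},\ T^{\mathsf b}_{\rm Lan}\le\exp\big(L^{d-2}e^{C\sqrt{\log L}}\big).$$

**Proposition 3.3.** *For all large even $L$, we have $T^{\rm per}_{\rm Lan}\ge\exp(\beta L^{d-2})$.*

Together with (2.1), these results show that for both dynamics and even $L$,
$$\log T^{\rm per}=L^{d-2+o(1)}\qquad\text{and}\qquad\sup_{\mathsf b}\log T^{\mathsf b}=L^{d-2+o(1)}.$$

**Remark 3.4.** The contribution of this article is the upper bound. Proposition 3.3 uses the familiar obstruction given by the winding number (cf. [Al, CS, COS, St]). It is not optimized, and is included to show that the exponent in Theorem 3.2 is the right one.

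### 3.3. Outlook

Section 4 bounds the interaction between spins in a quarter circle, and Section 5 counts defects. In Section 6 we construct bridges and prove Theorem 3.1. Theorem 3.2 is proved in Section 7 and Proposition 3.3 in Section 8.

## 4. Spins in a Quarter Circle

### 4.1. Two classical estimates

The first estimate is the two-sided rotation argument of Pfister [Pf].

**Lemma 4.1.** *For all configurations $\theta,\varphi$,*
$$H(\theta+\varphi)+H(\theta-\varphi)\le2H(\theta)+2H(\varphi).\tag{4.1}$$
*Let $P$ be either $\mu$, or $\mu$ conditioned on the spins in a set where $\varphi$ vanishes. Then every event $\mathcal A$ satisfies*
$$P(\mathcal A+\varphi)\ge e^{-2\beta H(\varphi)}P(\mathcal A)^2.$$

*Proof.* On each edge, $2-\cos(a+b)-\cos(a-b)=2(1-\cos a)+2\cos a\,(1-\cos b)$, which gives (4.1). By the invariance of $d\theta$, the Cauchy–Schwarz inequality and (4.1), we have $P(\mathcal A+\varphi)P(\mathcal A-\varphi)\ge e^{-2\beta H(\varphi)}P(\mathcal A)^2$. Finally, $P(\mathcal A-\varphi)\le1$. ∎

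**Theorem 4.2** (Gaussian domination [FSS]). *Let $X$ be a real-linear functional on functions $f:\mathbb T\to\mathbb C$ such that $|X(f)|\le\sigma\|\nabla f\|$. Then $\mu(e^{X(S)})\le e^{\sigma^2/(2\beta)}$. In particular, $\mu(X(S)\ge x)\le e^{-\beta x^2/(2\sigma^2)}$ for $x>0$.*

### 4.2. Interaction bound

Let $Q=[-\pi/4,\pi/4]$. The goal of this subsection is the following estimate, which holds at every temperature.

**Proposition 4.3.** *Let $A,B\subseteq\mathbb T$, and let $\psi:\mathbb T\to\mathbb R$ equal $0$ on $A$ and $1$ on $B$. If all angles of $\eta_A$ and $\eta_B$ lie in $Q$, then*
$$\Big|\log\frac{p(\eta_A,\eta_B)}{p(\eta_A)p(\eta_B)}\Big|\le5\beta\|\nabla\psi\|^2.$$

We need a correlation inequality from [Mo, Du, KPV]. We recall a proof through the moduli of the two components, in the manner of [Ch].

**Lemma 4.4.** *Tilt $\mu$ by $\exp\sum_x(s_x\cos\theta_x+s'_x\sin\theta_x)$, where $s_x,s'_x\ge0$. Under the tilted measure,*
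$$\mathrm{Cov}(\cos\theta_x,\cos\theta_y)\ge0,\qquad\mathrm{Cov}(\sin\theta_x,\sin\theta_y)\ge0,\qquad\mathrm{Cov}(\cos\theta_x,\sin\theta_y)\le0.$$

*Proof.* Write $\cos\theta_x=\sigma_x\cos\alpha_x$ and $\sin\theta_x=\sigma'_x\sin\alpha_x$, where $\alpha_x\in[0,\pi/2]$ and $\sigma_x,\sigma'_x=\pm1$. Given $\alpha$, the fields $\sigma$ and $\sigma'$ are independent Ising ferromagnets with non-negative external fields.

By the Griffiths inequalities, the logarithms of their partition functions have non-negative mixed second derivatives in the variables $(\cos\alpha_x)$ and $(\sin\alpha_x)$, respectively. The same is then true in the variables $(\alpha_x)$, so the law of $\alpha$ satisfies the FKG inequality.

The Griffiths inequalities also show that the conditional mean of $\cos\theta_x$ decreases in $\alpha$ and that of $\sin\theta_x$ increases. Conditional covariances are non-negative within a component and zero between components. The law of total covariance gives the three claims. ∎

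*Proof of Proposition 4.3.* By rotation invariance, we may replace $Q$ by $[0,\pi/2]$. Fix $\varrho>0$ and apply fields $s_x,s_x'\in[0,\varrho]$ on $A\cup B$. Let $\lambda$ and $\lambda'$ collect the variables $(s_x,-s'_x)$ on $A$ and on $B$, and let $G(\lambda,\lambda')$ be the logarithm of the partition function. By Lemma 4.4, every derivative $\partial_\lambda\partial_{\lambda'}G$ is non-negative.

The largest value $\lambda_+$ is the field of strength $\varrho$ in direction $0$. The smallest value $\lambda_-$ is the field of strength $\varrho$ in direction $\pi/2$. The function
$$\Gamma(\lambda,\lambda')=G(\lambda,\lambda')-G(\lambda,\lambda'_-)-G(\lambda_-,\lambda')+G(\lambda_-,\lambda'_-)$$
increases in both arguments, so it takes values in $[0,\Gamma_+]$, where $\Gamma_+=\Gamma(\lambda_+,\lambda'_+)$. Since $G$ and $\Gamma$ have the same mixed differences,
$$|G(\lambda,\lambda')-G(\lambda,0)-G(0,\lambda')+G(0,0)|\le2\Gamma_+.\tag{4.2}$$

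Put $\varphi=\frac\pi2\psi$ and, for $\epsilon\in\{0,\pm1\}$,
$$Z_\epsilon=\int\exp\Big(-\beta H(\theta+\epsilon\varphi)+\varrho\sum_{x\in A\cup B}\cos\theta_x\Big)d\theta.$$
A change of variables gives $\Gamma_+=\log(Z_0^2/(Z_1Z_{-1}))$. By (4.1) and the Cauchy–Schwarz inequality,
$$\Gamma_+\le2\beta H(\varphi)\le\tfrac{\pi^2}4\beta\|\nabla\psi\|^2.$$

Now take $(s_x,s'_x)=\varrho(\cos\eta_x,\sin\eta_x)$ in (4.2) and let $\varrho\to\infty$. After normalization, $e^{\varrho\cos(\theta_x-\eta_x)}$ is an approximate identity at $\eta_x$. The normalizing constants cancel in (4.2), whose left-hand side therefore converges to the quantity to be bounded. ∎

## 5. Counting of Defects

In this section and the next, $M$ is a power of two and $m=\log M$. We fix a top scale $w=2^J\le M/16$.

### 5.1. Multiscale decomposition

An *index* is a pair $v=(j,z)$ with $0\le j\le J$ and $z\in2^j\mathbb T$. We call $j$ its level. Define
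$$h_v(x)=\prod_{i=1}^d\big(1-2^{-j}|x_i-z_i|\big)_+,\qquad a_v(f)=2^{-jd}\sum_xh_v(x)f(x),\qquad I_jf=\sum_za_{(j,z)}(f)\,h_{(j,z)}.$$
On each level the functions $h_v$ sum to one, and $I_0f=f$.

For $j<J$, put $c_v(f)=a_v(f)-I_{j+1}f(z)$. Since $I_{j+1}f$ is multilinear on each cell of the grid $2^j\mathbb T$, the sum of $c_v(f)h_v$ over level $j$ equals $I_jf-I_{j+1}f$. Thus
$$f=I_Jf+\sum_{v:\,j<J}c_v(f)\,h_v.\tag{5.1}$$
Note that $|a_v(S)|\le1$ and $|c_v(S)|\le2$.

Let $B_v$ be the ball of radius $2^{j+2}$ around $z$. The functional $c_v$ vanishes on constants, and its kernel is supported in $B_v$ and bounded by $C_d2^{-jd}$. The Poincaré inequality in $B_v$ and the bounded overlap of these balls give, for each $j<J$,
$$\sum_z2^{j(d-2)}|c_{(j,z)}(f)|^2\le C_d\|\nabla f\|^2.\tag{5.2}$$

**Definition 5.1.** Let $\varepsilon_0=1/100$. All indices in this definition have level $j<J$.

1. An index $v$ is a *defect* if $|c_v(S)|>\varepsilon_0(1+j)^{-2}$.
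2. The *weight* of $v$ is $\kappa(v)=\kappa_j=2^{j(d-2)}(1+j)^{-6}$. The weight of a set of indices is the sum of their weights.
3. A *chain* is a sequence of distinct indices in which consecutive balls $B_v$ intersect. It is *heavy* if its weight is at least $m$.
4. A *packing* is a family of pairwise disjoint heavy chains consisting of defects.

Since $d\ge3$, we have
$$\kappa_j\ge c_d\qquad\text{and}\qquad2^j\le2^{j(d-2)}\le C_d\,m^6\kappa_j.\tag{5.3}$$

### 5.2. Weight of packings

**Proposition 5.2.** *If $\beta\ge\beta_0(d)$, then for every $x>0$ the $\mu$-probability that some packing has weight at least $x$ is at most $e^{1-x}$.*

**Lemma 5.3.** *If $\beta\ge\beta_0(d)$, the probability that all indices of a given set $\mathcal W$ are defects is at most $e^{-c_d\beta\kappa(\mathcal W)}$.*

*Proof.* On this event there are directions $u_v\in\{\pm1,\pm i\}$ for which the functional
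$$X(f)=\sum_{v\in\mathcal W}2^{j(d-2)}(1+j)^{-4}\operatorname{Re}\big(\bar u_vc_v(f)\big)$$
satisfies $X(S)\ge\frac12\varepsilon_0\kappa(\mathcal W)$. By the Cauchy–Schwarz inequality and (5.2),
$$|X(f)|^2\le\kappa(\mathcal W)\sum_v(1+j)^{-2}2^{j(d-2)}|c_v(f)|^2\le C_d\,\kappa(\mathcal W)\|\nabla f\|^2.$$
Theorem 4.2 bounds the probability for each choice of directions by $e^{-c_d\beta\kappa(\mathcal W)}$. The number of choices is $4^{|\mathcal W|}\le e^{C_d\kappa(\mathcal W)}$, and this factor is absorbed when $\beta$ is large. ∎

*Proof of Proposition 5.2.* The ball of an index of level $j$ meets the balls of at most $(17\cdot2^j)^d$ indices of any given level. Choose $a=a(d)\ge d$ such that
$$\sum_{j\ge0}(17\cdot2^j)^de^{-a\kappa_j}\le\tfrac12.$$
Summing over the first position and the successive levels of a chain $\gamma$, we get $\sum_\gamma e^{-a\kappa(\gamma)}\le M^d$. Therefore
$$\sum_{\gamma\text{ heavy}}e^{-2a\kappa(\gamma)}\le M^de^{-am}\le1.$$

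Take $\beta_0$ so large that the rate $c_d\beta$ in Lemma 5.3 is at least $2a+1$. A union bound over families of disjoint heavy chains bounds the probability in question by
$$e^{-x}\prod_{\gamma\text{ heavy}}\big(1+e^{-2a\kappa(\gamma)}\big)\le e^{1-x}.\qquad∎$$

## 6. Bridges

In this section we prove Theorem 3.1. For $r\ge2$, let $\Theta(r)\geq0$ be the smallest constant such that
$$\Psi(A,B)\le\Theta(r)\,|U|,\qquad U=\mathbb T\setminus(A\cup B),$$
for all non-empty $A,B$ with $\operatorname{dist}(A,B)\ge r$. Deleting the edges that meet $U$ makes $\theta_A$ and $\theta_B$ independent, and changes all densities by a factor of at most $e^{C|U|}$. Hence
$$\Theta(r)\le C.\tag{6.1}$$

Now let $r\ge m^{17}$, fix such a pair $A,B$, and write $g(x)=\operatorname{dist}(x,A\cup B)$. The set $U$ contains a ball of radius $r/2-2$, so $|U|\ge cr^2$.

**Definition 6.1.** Let $\mathcal C_A$ consist of $A$ and all sites reachable from $A$ by a path whose sites, apart from the first, have angles outside $Q$. Its external vertex boundary $\partial\mathcal C_A$ is the *bridge* around $A$; all angles on the bridge lie in $Q$. Let $\mathcal G_A$ be the event that $\mathcal C_A\cup\partial\mathcal C_A$ lies within distance $r/3$ of $A$. Define $\mathcal C_B$ and $\mathcal G_B$ in the same way, and put $\mathcal G=\mathcal G_A\cap\mathcal G_B$.

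### 6.1. Construction of bridges

**Proposition 6.2.** *For all values of $\theta_A$ and $\theta_B$, we have $\mu(\mathcal G\mid\theta_A,\theta_B)\ge e^{-E}$, where*
$$E=C|U|\Big(\frac{m^{17}}{r^2}+\frac{\Theta(r/10)}m\Big).$$

*Proof.* Write $P=\mu(\,\cdot\mid\theta_A,\theta_B)$. Choose the top scale so that $r/(2m^9)<w\le r/m^9$. In particular, $w\ge m^8/2$.

**(Step 1: Weight of defects under $P$.)** Let $W=\{g\ge r/10\}$ and $\Delta=\Theta(r/10)|U|$. Applying the definition of $\Theta$ to $W$ and $A\cup B$, we see that the law of $\theta_W$ under $P$ is at most $e^\Delta$ times its law under $\mu$.

Consider only indices with $B_v\subseteq W$. Whether such an index is a defect depends only on $\theta_W$. By Proposition 5.2, with $P$-probability at least $1/2$, every packing of such indices has weight at most $\Delta+2$. Call such a configuration *good*.

For a good $\theta$, fix a packing of such indices that is maximal under inclusion, and let $\mathcal W$ be the set of its indices. Then $\kappa(\mathcal W)\le\Delta+2$, and no heavy chain can be formed from the remaining defects with $B_v\subseteq W$.

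**(Step 2: Choice of a layer.)** Let $t$ range over the multiples of $20w$ in $[r/5,r/4]$. There are $n\ge r/(500w)$ of them. The layers $Y_t=\{|g-t|\le9w\}$ are disjoint and contained in $W\subseteq U$. Let $\mathcal W_t$ be the set of $(j,z)\in\mathcal W$ with $z\in Y_t$. By averaging over $t$, each good $\theta$ has a layer such that
$$\frac{|Y_t|}{w^2}+\kappa(\mathcal W_t)\le\Xi:=1+\frac{|U|w^{-2}+\Delta+2}n.\tag{6.2}$$
Our choice of $w$ and the bound $|U|\ge cr^2$ give
$$\Xi\le C|U|\big(m^9r^{-2}+m^{-9}\Theta(r/10)\big).\tag{6.3}$$

**(Step 3: A small family of rotations.)** A *list* consists of a value of $t$, a set $\mathcal V$ of indices with
$$\sum_{v\in\mathcal V}2^{j(d-2)}\le C_1m^6\,\Xi,$$
and numbers $b_v\in M^{-1}(\mathbb Z+i\mathbb Z)$ with $|b_v|\le3$ for $v\in\mathcal V$. The constant $C_1=C_1(d)$ is fixed in Step 4. There are at most $\exp(Cm^7\Xi)$ lists.

Given a list, set
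$$\chi=\min\{1,\,(2-|g-t|/w)_+\},\qquad V=1+\chi\sum_{v\in\mathcal V}b_vh_v.$$
The contribution of level $j$ to $V$ has gradient at most $C2^{-j}$, and this gradient is supported on at most $C2^{jd}$ edges per index. There are at most $Cm$ levels, so the Cauchy–Schwarz inequality gives $\|\nabla V\|^2\le Cm^7\Xi$.

We project $V$ onto the circle by the averaging device of Hardt and Lin [HL]. For $y\in\mathbb C$, let $\pi_y(z)=(z-y)/|z-y|$. If $|z-z'|=u$, then
$$|\pi_y(z)-\pi_y(z')|^2\le4\min\{1,\,u^2/|z-y|^2\}.$$
The average of the right-hand side over the disc $|y|\le\varepsilon_0$ is at most
$$Cu^2\big(1+\log_+(1/u)\big)\le C(mu^2+M^{-d}).$$
Summing over edges, we find a point $y$ of this disc, outside the range of $V$, such that the configuration $\varphi$ defined by
$$e^{i\varphi_x}=\overline{\pi_y(V(x))}\;\pi_y(1)$$
satisfies
$$H(\varphi)\le Cm^8\Xi.\tag{6.4}$$
We have $\varphi=0$ wherever $\chi=0$, and in particular on $A\cup B$. Fix one such $\varphi$ for each list, and let $\Phi$ be the resulting family. It does not depend on $\theta$.

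**(Step 4: Every good $\theta$ has some $\varphi\in\Phi$ with $\theta+\varphi\in\mathcal G$.)** Take $t$ from (6.2). Let $\mathcal V$ consist of $\mathcal W_t$ and the indices of level $J$ with $\chi h_v\not\equiv0$. For the latter indices, the cubes $z+[0,w)^d$ are disjoint subsets of $Y_t$, so there are at most $|Y_t|w^{-d}$ of them. By (5.3) and (6.2), $\mathcal V$ is admissible for a suitable $C_1$.

Choose $b_v$ within $1/M$ of $a_v(S)-1$ on level $J$, and within $1/M$ of $c_v(S)$ on $\mathcal W_t$. This defines a list, and hence $V$ and $\varphi$.

Let $x$ belong to the *core* $\{|g-t|\le w\}$, on which $\chi=1$. Every index of level $j<J$ with $h_v(x)\ne0$ has $B_v\subseteq Y_t$. Suppose that none of these indices is a defect outside $\mathcal W$. Then (5.1) gives
$$|S_x-V(x)|\le\sum_{j\ge0}\varepsilon_0(1+j)^{-2}+\frac{J+1}M\le3\varepsilon_0.$$
Consequently $|\theta_x+\varphi_x|\le\arcsin(4\varepsilon_0)+\arcsin\varepsilon_0<\pi/4$. Thus every core site $x$ with $\theta_x+\varphi_x\notin Q$ lies in the support of $h_v$ for some defect $v\notin\mathcal W$ with $B_v\subseteq W$.

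Assume that $\theta+\varphi\notin\mathcal G$. Since $t+w<r/3$, some path of core sites with $\theta_x+\varphi_x\notin Q$ leads from $\{g=t-w\}$ to $\{g=t+w\}$. The defects attached to consecutive sites of this path have intersecting balls. After erasing loops, we obtain a chain of defects outside $\mathcal W$ with $\sum2^{j+3}\ge2w$. By (5.3), its weight is at least $c_dw/m^6\ge m$. This contradicts the maximality in Step 1.

**(Step 5: Conclusion.)** By Steps 1 and 4, some $\varphi\in\Phi$ satisfies $P(\mathcal G-\varphi)\ge1/(2|\Phi|)$. Apply Lemma 4.1 to $\mathcal A=\mathcal G-\varphi$. With (6.4), this yields
$$P(\mathcal G)\ge\frac{e^{-2\beta H(\varphi)}}{4|\Phi|^2}\ge e^{-Cm^8\Xi}.$$
The proposition follows from (6.3). ∎

### 6.2. Proof of Theorem 3.1

Let $D$ and $D'$ be possible values of $\mathcal C_A$ and $\mathcal C_B$ on $\mathcal G$. Write $\bar D=D\cup\partial D$, and similarly $\bar D'$. These two sets are disjoint, and the event $\{\mathcal C_A=D\}$ depends only on $\theta_{\bar D}$. By the Markov property,
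$$\frac{p(\theta_{\bar D},\theta_{\bar D'})}{p(\theta_{\bar D})\,p(\theta_{\bar D'})}=\frac{p(\theta_{\partial D},\theta_{\partial D'})}{p(\theta_{\partial D})\,p(\theta_{\partial D'})}.$$

On $\{\mathcal C_A=D,\ \mathcal C_B=D'\}$, all angles on the right-hand side lie in $Q$. Apply Proposition 4.3 with
$$\psi=\min\{1,\,(3\operatorname{dist}(\cdot,A)/r-1)_+\}.$$
This function is $0$ on $\bar D$ and $1$ on $\bar D'$, and $\|\nabla\psi\|^2\le C|U|/r^2$. Hence the ratio above lies in $[e^{-E'},e^{E'}]$, where $E'=C|U|/r^2$.

Multiply by the denominator on the left, integrate over the spins in $\bar D\setminus A$ and $\bar D'\setminus B$ on the two events, and sum over $D,D'$. We obtain
$$e^{-E'}\le\frac{p(\theta_A,\theta_B)\;\mu(\mathcal G\mid\theta_A,\theta_B)}{p(\theta_A)\,\mu(\mathcal G_A\mid\theta_A)\;p(\theta_B)\,\mu(\mathcal G_B\mid\theta_B)}\le e^{E'}.$$
By Proposition 6.2 and averaging, each of the three conditional probabilities lies in $[e^{-E},1]$. Therefore $\Psi(A,B)\le E'+2E$, which means that
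$$r^2\Theta(r)\le Cm^{17}+\frac Cm\Big(\frac r{10}\Big)^2\Theta\Big(\frac r{10}\Big)\qquad\text{for }r\ge m^{17}.$$

For $2\le r<m^{17}$, (6.1) gives $r^2\Theta(r)\le Cm^{34}$. The supremum $\Theta_*$ of $r^2\Theta(r)$ is finite, since $\Theta(r)=0$ for $r>M$. It satisfies $\Theta_*\le Cm^{34}+(C/m)\Theta_*$, and so $\Theta_*\le Cm^{34}$ for large $M$. ∎

## 7. Upper Bound for the Relaxation Time

We now deduce Theorem 3.2 by a recursion on overlapping blocks, following the scheme of [Ma, LS].

Identify $\Lambda$ with $(\mathbb Z/L\mathbb Z)^d$. For every $\mathsf b$, the measure $\mu^{\mathsf b}$ is a nearest-neighbor Markov field on this torus. The boundary condition affects only the *seam*, the set of sites having a coordinate in $\{1,L\}$.

For $K\subseteq\Lambda$ and $s\ge2$, let $K^{[s]}=\{y:\operatorname{dist}(y,K)<s\}$. Embed $\Lambda$ in $\mathbb T$, where $M\in[4L,8L)$ is a power of two. If $K^{[s]}$ avoids the seam, then $\mu^{\mathsf b}$ and $\mu$ have the same conditional laws in $K^{[s]}$. Theorem 3.1 then gives, for all values of the conditioning spins,
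$$\mu^{\mathsf b}\big(\theta_K\in\cdot\mid\theta_{\Lambda\setminus K^{[s]}}\big)\ge\exp\big(-C(\log L)^{34}|K^{[s]}|s^{-2}\big)\,\mu(\theta_K\in\cdot).\tag{7.1}$$

### 7.1. Cross-sections

A *rectangle* is a product of $d$ arcs of $\mathbb Z/L\mathbb Z$, where the full circle counts as an arc. Let $R$ be a rectangle whose longest side $I$, say in the first direction, has length $\ell>100$.

Choose two subarcs $I_1,I_2\subset I$ of length $\lceil\ell/10\rceil$. They are placed at the two ends of $I$, or opposite each other if $I$ is the full circle. Define the rectangles
$$R_1=R\setminus\{x_1\in I_1\},\qquad R_2=R\setminus\{x_1\in I_2\}.$$

The set $I\setminus(I_1\cup I_2)$ has one or two components, each of length at least $\ell/3$. In each component, select a point at distance at least $\ell/20$ from its complement and from $\{1,L\}$. Let $\Sigma$ be the set of sites of $R$ whose first coordinate is a selected point. It separates $R\setminus R_1$ from $R\setminus R_2$ within $R$.

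**Lemma 7.1.** *There is a probability measure $\nu$ such that, for all values of the spins outside $R_1$,*
$$\mu^{\mathsf b}(\theta_\Sigma\in\cdot\mid\theta_{\Lambda\setminus R_1})\ge\epsilon\,\nu,\qquad\text{where}\quad\epsilon=\exp\big(-L^{d-2}e^{C\sqrt{\log L}}\big).$$

*Proof.* For $i\ge2$, mark the points $1$ and $L$ in the $i$-th coordinate circle, together with the endpoints of the $i$-th side of $R$ if it is not the full circle. Let $\rho(x)$ be the minimum over $i\ge2$ of the distance from $x_i$ to the marked points. This function is $1$-Lipschitz and takes values in $[0,\ell]$ on $R$. For fixed $x_1$, each of its level sets has at most $C\ell^{d-2}$ sites in $R$.

Let $q=\lceil e^{\sqrt{\log L}}\rceil$ and $s_i=\ell q^{-i}$. Let $n$ be the last index with $s_n\ge2$, so that $n\le\sqrt{\log L}$. Starting from $F_0=\{0,\dots,\ell\}$, define for $1\le i\le n$
$$F_i=\{k\in F_{i-1}:\operatorname{dist}(k,\mathbb Z\setminus F_{i-1})<s_i+1\},\qquad K_i=\{x\in\Sigma:\rho(x)\in F_{i-1}\setminus F_i\}.$$
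By induction, $F_i$ is a union of at most $2^i$ intervals and $|F_i|\le2^{i+1}s_i$.

Every $y\in K_i^{[s_i]}$ has $\rho(y)\in F_{i-1}$ and $\rho(y)\ge1$. Its first coordinate is within $s_i<\ell/20$ of a selected point. Hence $K_i^{[s_i]}$ lies in $R_1$, avoids the seam, and is disjoint from $K_1,\dots,K_{i-1}$. Moreover,
$$|K_i^{[s_i]}|\,s_i^{-2}\le Cs_i\,|F_{i-1}|\,\ell^{d-2}s_i^{-2}\le C2^iq\,\ell^{d-2}.$$

Reveal the spins in $K_1,\dots,K_n$ in this order. At stage $i$, the conditional law is an average of laws to which (7.1) applies. It therefore dominates $\mu(\theta_{K_i}\in\cdot)$ up to the factor $\exp(-C(\log L)^{34}2^iq\ell^{d-2})$.

Since $s_n<2q$, at most $C2^nq\ell^{d-2}$ sites of $\Sigma$ remain. At each of them the conditional density is at least $c$. We take $\nu$ to be the product of the laws $\mu(\theta_{K_i}\in\cdot)$ and of the uniform law on the remaining sites. The claim follows because $(\log L)^{34}2^nq\le e^{C\sqrt{\log L}}$. ∎

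### 7.2. Proof of Theorem 3.2

Let $\gamma(R)$ be the smallest constant such that
$$\mathrm{Var}_\pi f\le\gamma(R)\sum_{x\in R}\pi(\mathrm{Var}_xf)$$
for all $f$ and all conditional measures $\pi=\mu^{\mathsf b}(\,\cdot\mid\theta_{\Lambda\setminus R})$. If every side of $R$ is at most $100$, then $\pi$ is comparable to a product measure, so $\gamma(R)\le C$.

Otherwise, fix $\pi$ and put $f_k=\pi(f\mid\theta_{R\setminus R_k})$ for $k=1,2$. By Lemma 7.1 and the Markov property, the conditional law of $\theta_{R\setminus R_2}$ given $\theta_{R\setminus R_1}$ dominates $\epsilon\nu'$. Here $\nu'$ is a probability measure that does not depend on $\theta_{R\setminus R_1}$. It follows that
$$\pi\big((f_1-f_2)^2\big)\ge\epsilon\iint(f_1-f_2)^2\,d\pi(\theta_{R\setminus R_1})\,d\nu'\ge\epsilon\,\mathrm{Var}_\pi f_1.$$
Consequently,
$$\mathrm{Var}_\pi f=\pi\big((f-f_1)^2\big)+\mathrm{Var}_\pi f_1\le\frac3\epsilon\sum_{k=1,2}\pi\big((f-f_k)^2\big)\le\frac3\epsilon\sum_{k=1,2}\gamma(R_k)\sum_{x\in R_k}\pi(\mathrm{Var}_xf).$$
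Thus $\gamma(R)\le6\epsilon^{-1}\max_k\gamma(R_k)$.

Each step shortens a longest side by a factor of at most $9/10$, so the recursion has depth at most $C\log L$. Therefore
$$T^{\mathsf b}_{\rm HB}=\gamma(\Lambda)\le C(6/\epsilon)^{C\log L}\le\exp\big(L^{d-2}e^{C\sqrt{\log L}}\big).$$
The bound for the Langevin dynamics follows from (2.1). ∎

## 8. Lower Bound for the Relaxation Time

In this last section we prove Proposition 3.3. Here $M=L$, so that $\mu=\mu^{\rm per}$. For $u\in H^1(\mathbb R^d/\mathbb Z^d;\mathbb C)$, let
$$\omega(u)=\frac1{2\pi}\int\operatorname{Im}(\bar u\,\partial_1u).$$

**Lemma 8.1.** *There is $\eta=\eta(d)\in(0,1/10)$ with the following property. If $\|\nabla u\|_2^2\le400\pi^2$ and $\int(1-|u|)^2\le2\eta$, then $\operatorname{dist}(\omega(u),\mathbb Z)<1/3$.*

*Proof.* Otherwise, a sequence of counterexamples with $\eta\to0$ has a subsequence converging weakly in $H^1$ and strongly in $L^2$. The limit $u$ satisfies $|u|=1$, and $\omega$ converges along this subsequence. A circle-valued $H^1$ map lifts on $\mathbb R^d$ to $u=e^{i\phi}$ with $\phi\in H^1_{\rm loc}$ [BZ]. The difference $\phi(\cdot+e_1)-\phi$ is in $H^1_{\rm loc}$ and takes values in $2\pi\mathbb Z$, so it is constant. Hence $\omega(u)\in\mathbb Z$, a contradiction. ∎

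*Proof of Proposition 3.3.* For integer vectors $k\in(-L/2,L/2]^d$, let $\hat S(k)=L^{-d}\sum_xS_xe^{-2\pi ik\cdot x/L}$, so that $\sum_k|\hat S(k)|^2=1$. Fix an integer $N_0$ with $\eta N_0^2\ge400$ and define
$$u(y)=\sum_{|k|\le N_0}\hat S(k)e^{2\pi ik\cdot y},\qquad\mathfrak e=\sum_{|k|\le N_0+1}|k|^2|\hat S(k)|^2,\qquad\tau=\sum_{|k|>N_0}|\hat S(k)|^2.$$
Then $\omega(u)=\sum_{|k|\le N_0}k_1|\hat S(k)|^2$ and $\|\nabla u\|_2^2\le4\pi^2\mathfrak e$. Comparing the integral with its Riemann sum, we also have $\int(1-|u|)^2\le\tau+o(1)$, uniformly in $\theta$.

Let $\lambda(k)=4\sum_i\sin^2(\pi k_i/L)\ge16|k|^2/L^2$, and let $a(k)\in[0,\beta/4]$ be an even function of $k\neq0$. Writing the exponential of a quadratic form as a Gaussian average and using Theorem 4.2, we get
$$\mu\Big(\exp\Big\{L^d\sum_{k\ne0}a(k)\lambda(k)|\hat S(k)|^2\Big\}\Big)\le\prod_{k\ne0}\Big(1-\frac{2a(k)}\beta\Big)^{-1}\le\exp\Big(\frac4\beta\sum_{k\neq0}a(k)\Big).$$
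Apply this first with $a=\frac\beta4\mathbf 1\{|k|\le N_0+1\}$, and then with $a=4\beta N_0^2L^{-2}\lambda^{-1}\mathbf 1\{|k|>N_0\}$. Since $\sum_{k\ne0}\lambda(k)^{-1}\le C_dL^d$, we obtain
$$\mu(\mathfrak e>x)\le Ce^{-4\beta xL^{d-2}},\qquad\mu(\tau>\eta)\le e^{-(4\beta\eta-C_d)N_0^2L^{d-2}}\le e^{-400\beta L^{d-2}},$$
the last inequality holding for $\beta\ge\beta_0(d)$. By Lemma 8.1,
$$\mu\big(\tfrac13\le\omega(u)\le\tfrac23\big)\le Ce^{-400\beta L^{d-2}}.\tag{8.1}$$

The event $\mathcal A=\{\mathfrak e\le1/100,\ \tau\le\eta\}$ has probability at least $1/2$ for large $L$, and $|\omega(u)|\le1/100$ on it. Adding $\varphi_x=2\pi x_1/L$ to $\theta$ translates $\hat S$ by $e_1$. On $\mathcal A+\varphi$ we therefore have $\omega(u)\ge1-\eta-3/100>2/3$. Since $H(\varphi)\le2\pi^2L^{d-2}$, Lemma 4.1 gives
$$\mu(\mathcal A+\varphi)\ge\tfrac14e^{-4\pi^2\beta L^{d-2}}.$$

Take $f=\min\{1,\,(3\omega(u)-1)_+\}$. It equals $0$ on $\mathcal A$ and $1$ on $\mathcal A+\varphi$, so $\mathrm{Var}(f)\ge\frac18e^{-4\pi^2\beta L^{d-2}}$. Its gradient is bounded and vanishes outside the event in (8.1), so $\mathcal E(f)\le Ce^{-400\beta L^{d-2}}$. The ratio of these two bounds exceeds $\exp(\beta L^{d-2})$ for large $L$. ∎
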